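\documentclass[reqno,10pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\ii}{\mathrm i}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Av}[1]{\big\langle #1\big\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\supp}{supp}
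\DeclareMathOperator{\dist}{dist}

\title[Tracy--Widom limit down to the localization threshold]{Tracy--Widom limit for Erd\H{o}s--R\'enyi graphs\\ down to the localization threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Erd\H{o}s--R\'enyi graph, edge universality, universal cover, loop equations}

\begin{document}

\begin{abstract}
We study the extreme nontrivial eigenvalues of the Erd\H{o}s--R\'enyi graph $G(N,d/N)$ for $(b_*+\epsilon)\log N\le d\ll N^{1/3}$, where $b_*=1/(\log4-1)$. Measured from the spectral radius of the universal cover of the graph, the eigenvalues at the two spectral edges converge to independent $\mathrm{Airy}_1$ point processes. In particular, the graph is Ramanujan with probability tending to about $69\%$. Measured from a deterministic point, the second largest eigenvalue is asymptotically Gaussian. The constant $b_*$ is optimal. Earlier limit theorems of either kind required $d\ge N^\epsilon$.
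\end{abstract}

\maketitle

\section{Introduction}

The Erd\H{o}s--R\'enyi graph $G(N,p)$ has $N$ vertices, any two of which are joined independently with probability $p$. If the mean degree $d=Np$ is large enough, its adjacency matrix has one eigenvalue near $d$, and the others fill the interval $[-2\sqrt d,2\sqrt d]$. This paper is about the fluctuations at the ends of that interval.

The Tracy--Widom law was established for $d\ge N^{2/3+\epsilon}$ by Erd\H{o}s, Knowles, Yau and Yin~\cite{EKYY1,EKYY2}. Lee and Schnelli~\cite{LS} reached $d\ge N^{1/3+\epsilon}$ by including a deterministic shift of the edge. Below $N^{1/3}$ the shift is random, and its Gaussian fluctuations dominate. This was shown by Huang, Landon and Yau~\cite{HLY} for $d\ge N^{2/9+\epsilon}$, and by He and Knowles~\cite{HK} for $d\ge N^\epsilon$. Jaehun Lee~\cite{Lee} constructed the shift to higher orders, and Huang and Yau~\cite{HY} proved that subtracting it restores the Tracy--Widom law for $d\ge N^\epsilon$. These works truncate an expansion in $d^{-1/2}$ at a finite order, so they need $d$ to grow polynomially. In the bulk, universality is now known for much smaller degrees~\cite{HeKn,Bulk}.

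At the edge there is an obstruction at
\[
d=b_*\log N,\qquad b_*=\frac1{\log4-1}\approx2.59 .
\]
Below this threshold, vertices of degree larger than $2d$ create outliers~\cite{ADK1,TY}, which have Poisson statistics and localized eigenvectors~\cite{ADK4}. Above it the eigenvectors are delocalized~\cite{ADK3}. To our knowledge, no limit law for the extreme eigenvalues was known between $b_*\log N$ and $N^{o(1)}$.

Our first main result is edge universality for $(b_*+\epsilon)\log N\le d\ll N^{1/3}$. It also identifies the random shift: the edge is the spectral radius of the universal cover of the graph. We thereby obtain an irregular counterpart of the theorem of Huang, McKenzie and Yau~\cite{HMY} that about $69\%$ of regular graphs are Ramanujan. Our second main result extends the Gaussian limit of~\cite{HLY,HK} to the same range.

The proof does not expand to high order in $d^{-1/2}$. We insert the Green function of the graph into the equations satisfied by the Green function of its universal cover, and test the result against the null vector of these equations at the edge. This cancels the contribution of all trees exactly. What remains has the size of the Tracy--Widom fluctuations and is needed only to leading order. It gives the edge loop equations, which determine the limit by a theorem of Bourgade and Huang~\cite{BH}.

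Section~\ref{sec:results} states the results, and Section~\ref{sec:outline} describes the strategy and the inputs from the literature. The random edge is constructed in Section~\ref{sec:tree}. Section~\ref{sec:local} states the key estimate and deduces bounds on the Stieltjes transform and on the extreme eigenvalues. The key estimate is proved in Section~\ref{sec:key}, and the limit theorems in Section~\ref{sec:tw}.

\emph{Notational conventions:} Constants $c,C>0$ are independent of $N$. We write $a\lesssim b$ for $a\le Cb$, $a\asymp b$ for $a\lesssim b\lesssim a$, and $a\ll b$ for $a=o(b)$. For $x\in\C^N$ we set $\av x=N^{-1}\sum_ix_i$, $\|x\|_q=\av{|x|^q}^{1/q}$ and $\|x\|=\|x\|_2$. Vectors are multiplied entrywise, and scalars are identified with constant vectors. The symbol $\av{\cdot}_{ij}$ denotes the average over the displayed indices, and $i\sim j$ means that $i$ and $j$ are adjacent.

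\section{Definitions and main results}\label{sec:results}

\subsection{The model}
Let $A$ be the adjacency matrix of $G(N,p)$, without loops, and let $\lambda_1\ge\dots\ge\lambda_N$ be its eigenvalues.

\begin{assumption}\label{ass}
For some fixed $\epsilon>0$, the mean degree $d=Np$ satisfies $(b_*+\epsilon)\log N\le d\ll N^{1/3}$.
\end{assumption}

The graph is then connected with probability $1-o(1)$. Its universal cover is the tree of non-backtracking walks starting from a fixed vertex. We denote by $\varrho$ the norm of the adjacency operator of this tree. Following Greenberg (see~\cite[Section~6]{HLW}), the graph is called \emph{Ramanujan} if $\max(\lambda_2,-\lambda_N)\le\varrho$.

Let $\chi_1>\chi_2>\cdots$ be the $\mathrm{Airy}_1$ point process, the limit of the GOE eigenvalues at the upper edge. The distribution function of $\chi_1$ is the Tracy--Widom function $F_1$.

\subsection{Main results}

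\begin{theorem}\label{thm:tw}
Under Assumption~\ref{ass}, for every fixed $k$, the two vectors
\[
\frac{N^{2/3}}{\sqrt d}\big(\lambda_{a+1}-\varrho\big)_{a=1}^k,\qquad
\frac{N^{2/3}}{\sqrt d}\big(-\lambda_{N+1-a}-\varrho\big)_{a=1}^k
\]
converge jointly in distribution to two independent copies of $(\chi_a)_{a=1}^k$. The same holds for the $k$ largest and the $k$ smallest eigenvalues of the centered matrix $A-\E A$.
\end{theorem}

\begin{corollary}
Under Assumption~\ref{ass}, the probability that $G(N,p)$ is Ramanujan converges to $F_1(0)^2\approx0.69$.
\end{corollary}

\begin{theorem}\label{thm:gauss}
Let $\bar d=N^{-1}\sum_{ij}A_{ij}$. Under Assumption~\ref{ass} there are deterministic $\varrho_N=(2+o(1))\sqrt d$ such that
\[
\sqrt N\Big(\lambda_2-\varrho_N-\frac{\bar d-\E\bar d}{\sqrt d}\Big)\to0
\]
in probability. In particular, $\sqrt{N/2}\,(\lambda_2-\varrho_N)$ converges in distribution to a standard Gaussian. The same holds with $\lambda_2$ replaced by $\varrho$, by $-\lambda_N$, or by the largest eigenvalue of $A-\E A$.
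\end{theorem}

\begin{remark}
By~\cite{ADK4}, the constant $b_*$ cannot be lowered. The upper end of our range overlaps with that of~\cite{HLY,HY}. We do not treat the window $d=(b_*+o(1))\log N$. Unlike~\cite{LS,HY}, we consider only the Erd\H{o}s--R\'enyi ensemble and not general distributions of the entries.
\end{remark}

\section{Strategy and outline of proofs}\label{sec:outline}

Assumption~\ref{ass} is in force from now on. We set
\[
h=d^{-1/2},\qquad \beta=N^{-1/3},\qquad \tau=1/100,\qquad P=A/d,\qquad \alpha=P\one ,
\]
where $\one=(1,\dots,1)^{\mathrm T}$. Note that $p\ll\beta^2$. To treat both matrices at once, fix $\theta\in\{0,1\}$ and let
\[
H=h(A-\theta p\one\one^{\mathrm T}),\qquad G(z)=(z-H)^{-1},\qquad g_i=G_{ii},\qquad m=\av g .
\]
With this sign convention $m\approx1$ near $z=2$. For $\theta=1$, the matrix $H$ differs from $h(A-\E A)$ by the negligible scalar $ph$.

\subsection{Outline}
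The diagonal Green function entries of the universal cover solve a system $\Phi(\gamma)=z$ of $N$ equations, which goes back to Aomoto~\cite{Ao}; see~\cite{GK} for its relation to the spectral radius. We construct a solution $\gamma$ at $z=L=h\varrho$, where the symmetric Jacobian $\Phi'(\gamma)$ has a null vector $v$. For $z=L+w$ we study
\begin{equation}\label{eq:Q}
s(w)=\av\gamma-m(L+w),\qquad Q=\Av{ug\,(z-\Phi(g))},\qquad u=v/\gamma .
\end{equation}
There is no term linear in $g-\gamma$ in $Q$, and $Q\approx w-s^2$.

On the other hand, $Q$ is essentially a sum over edges. We compute its expectation against test functions by adding one edge, as in the Stein--Chen method~\cite{Ch}. This produces the terms of the GOE loop equation, and one further term that is linear in the off-diagonal entries of $G$. A second addition of an edge shows that this term is negligible.

The use of edge loop equations for graphs originates in~\cite{HMY}. Our tail bounds are a variant of the recursive moment estimate of~\cite{LS}, with cutoffs in place of moments. As in~\cite{HK}, we exclude outliers by estimating the imaginary part of the self-consistent equation separately.

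\subsection{Preliminaries}
By Chernoff's bound we may fix $\kappa>0$ with $\P(\mathrm{Bin}(N,p)\ge(2-3\kappa)d)\le N^{-1-\kappa}$. Let $d_*=\lfloor(2-2\kappa)d\rfloor$. For $a=0,1$, let $\Omega_a$ be the event that all degrees are at most $d_*+a$. Then $\P(\Omega_0)\to1$, and $\max_i\alpha_i\le2-2\kappa+o(1)$ on $\Omega_1$. We call a property \emph{typical} if the probability that $\Omega_1$ occurs and the property fails is $O(N^{-100})$.

\begin{proposition}\label{prop:known}
The following two properties are typical.
\begin{enumerate}
\item[(i)] $\|A-p\one\one^{\mathrm T}\|_{\mathrm{op}}\le C_0\sqrt d$. In particular, $\|\alpha-1\|\lesssim h$.
\item[(ii)] Uniformly for $1\le|\re z|\le3$ and $N^{-1+\tau}\le\im z\le1$,
\[
\max_{ij}|G_{ij}|\lesssim1,\qquad\min_i|g_i|\gtrsim1,\qquad m(z)=\tfrac12\big(z-\sqrt{z^2-4}\big)+o(1).
\]
\end{enumerate}
Moreover, with probability $1-o(1)$:
\begin{enumerate}
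\item[(iii)] $\|A-\E A\|_{\mathrm{op}}\le(2+o(1))\sqrt d$, the graph is connected, and $\min_i\alpha_i\gtrsim1$.
\end{enumerate}
\end{proposition}

Part (i) is the bound of~\cite{FO} in the form of~\cite[Theorem~5.2]{LR}. Part (ii) is the local law. It is~\cite[Theorem~3.1 and Lemma~3.2]{ADK3} for $d\asymp\log N$, it is~\cite[Theorem~2.2]{HKM} with $r=\log N$ for $\log N\ll d\le N^{\tau/4}$, and it is~\cite[Theorems~2.8 and~2.9]{EKYY1} for larger $d$. (The variance of the diagonal entries plays no role in the last reference; see~\cite[Section~2]{HK}.) By passing to subsequences, these cases suffice. For (iii) see~\cite{ADK1,BBK} and~\cite[Lemma~2.2]{ADK3}.

A holomorphic function $S:\C^+\to\C^+\cup\R$ is called \emph{particle-generated} if the measure in its Nevanlinna representation is a locally finite sum of unit masses. We extend it by $S(\overline W)=\overline{S(W)}$ and write
\[
\mathcal K(W,W')=\partial_{W'}\frac{S(W)-S(W')}{W-W'} .
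\]

\begin{theorem}[{\cite[Theorem~1.11]{BH}}]\label{thm:BH}
Let $S$ be a random particle-generated function whose values have finite moments of all orders. Suppose that for all $n\ge1$ and $W_1,\dots,W_n\in\C\setminus\R$,
\begin{equation}\label{eq:loop}
\E\bigg[\big(S(W_1)^2-W_1+S'(W_1)\big)\prod_{l=2}^nS(W_l)+2\sum_{l=2}^n\mathcal K(W_1,W_l)\prod_{l'\ne1,l}S(W_{l'})\bigg]=0 .
\end{equation}
Then the poles of $S$ form the $\mathrm{Airy}_1$ point process.
\end{theorem}

We also need two elementary counts. Let $\ell_*=\lceil\log N/\log d\rceil$. Since $d\to\infty$, we have $C^{\ell_*}=N^{o(1)}$.

\begin{lemma}\label{lem:count}
The following are typical. At most $N^\tau/d$ vertices have degree at least $d_*$. For each $\ell\le\ell_*$, at most $N^{\tau/2}(2d)^\ell$ vertices $j$ admit a non-backtracking walk from $j$ to $j$ with length in $[1,\ell]$.
\end{lemma}

\begin{proof}
Fix a large $k$. The probability that $k$ vertices have degree at least $d_*$ is at most $N^k\P(\mathrm{Bin}(N,p)\ge d_*-k)^k\le N^{-\kappa k}$. If $d\ge(\log N)^2$, there is typically no such vertex at all. This proves the first claim.

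Stop a walk as in the second claim at its first self-intersection. This gives a path from $j$ ending in a cycle, contained in the ball of radius $\ell/2$ around $j$. The expected number of such rooted subgraphs is at most $\ell^2d^\ell$. So the expected number of vertex-disjoint $k$-tuples of them is at most $(\ell^2d^\ell)^k$. If the number $n$ of vertices $j$ exceeds $N^{\tau/2}(2d)^\ell$, then on $\Omega_1$ there are at least $(n/2)^k$ tuples of them at mutual distances larger than $\ell$. Markov's inequality concludes the proof.
\end{proof}

\section{The random edge and the universal cover}\label{sec:tree}

Let $\Gamma(x)$ be the analytic solution of $\Gamma(1+\Gamma)=x$ near $0$ with $\Gamma(0)=0$. For a bounded vector $\gamma$ put $\Gamma_{ij}=\Gamma(h^2\gamma_i\gamma_j)$ and
\[
\zeta_{ij}=\frac{\gamma_i}{1+\Gamma_{ij}}\quad(i\sim j),\qquad y_i=h^2\sum_{k\sim i}\zeta_{ki},\qquad\Phi_i(\gamma)=\frac1{\gamma_i}+y_i .
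\]
Since $h^2\gamma_i\zeta_{ki}=\Gamma_{ik}$, we have for every $j\sim i$, identically in $\gamma$,
\begin{equation}\label{eq:Phi}
\Phi_i(\gamma)=\frac1{\gamma_i}\Big(1+\sum_{k\sim i}\Gamma_{ik}\Big)=\frac1{\zeta_{ij}}+h^2\sum_{k\sim i,\,k\ne j}\zeta_{ki} .
\end{equation}
The Jacobian $\Phi'(\gamma)$ is symmetric, because $\partial_j\Phi_i=h^2A_{ij}/(1+2\Gamma_{ij})$ for $j\ne i$. The equation $\Phi'(\gamma)v=0$ reads $v=\gamma^2\hat y$, where
\[
\hat y_i=\Big(1+\sum_{k\sim i}\frac{\Gamma_{ik}^2}{1+2\Gamma_{ik}}\Big)^{-1}h^2\sum_{k\sim i}\frac{v_k}{1+2\Gamma_{ik}} .
\]
If $\gamma$, $v$ and $\alpha$ are bounded, then $y-P\gamma$ and $\hat y-Pv$ are entrywise $O(h^2)$, and they are $O(h^2)$-Lipschitz functions of $(\gamma,v)$ in every norm $\|\cdot\|_q$.

\subsection{Construction and stability}

\begin{proposition}\label{prop:tree}
Typically, one can assign to $A$ a number $L$ and vectors $\gamma,v$ such that
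\begin{gather}
\Phi(\gamma)=L,\qquad\Phi'(\gamma)v=0,\label{eq:crit}\\
\gamma_i\asymp1,\qquad\max_i|v_i/\gamma_i^2-\alpha_i|=o(1),\qquad|L-2|+\|\gamma-1\|+\|v-1\|\lesssim h.\label{eq:size}
\end{gather}
Let $A,A'$ be two such graphs, let $\mathsf n_i=\sum_j|A'_{ij}-A_{ij}|$, and let $\delta$ denote the increment from $A$ to $A'$. Then for $q\in\{2,(1-\tau)^{-1}\}$,
\begin{equation}\label{eq:stab}
\|\delta\gamma\|_q+\|\delta v\|_q\lesssim h^2\|\mathsf n\|_q,\qquad|\delta L|\lesssim h^2\av{\mathsf n}.
\end{equation}
If $A'$ arises from $A$ by adding the edge $jk$, then
\begin{equation}\label{eq:dL}
\delta L=\frac{h^2}N\big(v_j\gamma_k+v_k\gamma_j+O(h)\big).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: a truncated system.} Consider any graph with degrees at most $3d$ and $\|A-p\one\one^{\mathrm T}\|_{\mathrm{op}}\le(C_0+2)\sqrt d$. Let $\Pi x=\av x$ and $x^\perp=x-\av x$. The operator $P-\Pi$ has norm $O(h)$ for $\|\cdot\|_2$ and $O(1)$ for $\|\cdot\|_1$. By interpolation it has norm $o(1)$ for both values of $q$.

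Let $\mathcal X$ be the set of pairs $x,\hat x\in\R^N$ with $\av{\hat x}=0$ and $\|x\|+\|\hat x\|\le\sqrt h$. On $\mathcal X$ define
\[
\gamma_i=\frac1{\max(1-x_i,\kappa/2)},\qquad v_i=\gamma_i^2\min\big((1+\hat x_i)_+,3\big),\qquad
\mathcal T(x,\hat x)=\Big(y^\perp+\av x-\tfrac12(\av{\hat y}-1),\ \hat y^\perp\Big).
\]
The pair $(\gamma_i,v_i)$ is a bounded Lipschitz function of $(x_i,\hat x_i)$. Near the origin it is smooth, and $v_i$ has linear part $2x_i+\hat x_i$. For two points of $\mathcal X$ the increments therefore satisfy
\[
|\delta v_i-2\delta x_i-\delta\hat x_i|\lesssim\omega_i(|\delta x_i|+|\delta\hat x_i|),\qquad0\le\omega_i\le1,\quad\|\omega\|\lesssim\sqrt h .
\]
Put $X=\|\delta x\|_q+\|\delta\hat x\|_q$. H\"older's inequality and the bound on $P-\Pi$ give
\[
\av{\delta\hat y}=2\av{\delta x}+o(X),\qquad\|\delta y^\perp\|_q+\|\delta\hat y^\perp\|_q=o(X).
\]
Thus $\mathcal T$ is $o(1)$-Lipschitz in both norms. As $\|\mathcal T(0,0)\|\lesssim h$, it has a unique fixed point in $\mathcal X$, of norm $O(h)$. There $\av{\hat y}=1$ and $1+\hat x=\hat y$. Setting $L=1-\av x+\av y=2+O(h)$, we also have $1-x=L-y$.

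Changing the graph changes $\mathcal T$ at a given point by $O(h^2\|\mathsf n\|_q)$. This proves the first bound in~\eqref{eq:stab} for the truncated system.

\emph{Step 2: the truncation is inactive.} As in~\cite{ADK2}, we use that most neighbors of every vertex are well behaved. Fix $i$, and let $\gamma^\circ,v^\circ$ belong to the graph with all edges at $i$ deleted. On $\Omega_1$ and under Proposition~\ref{prop:known}(i), this graph satisfies the conditions of Step~1. Whenever it satisfies them, the numbers $X_j=|\gamma_j^\circ-1|+|v^\circ_j-1|$ are bounded, have average $O(h)$, and do not depend on the $i$-th row of $A$. With $a=(\log d)^{-1/2}$, Chernoff's bound for this row gives
\[
\P\big((PX)_i\ge a\big)\le(Ch/a)^{cad}\le\exp(-cd\sqrt{\log d}).
\]
By Step~1, $\|\gamma-\gamma^\circ\|+\|v-v^\circ\|\lesssim N^{-1/2}$. Hence $(P|\gamma-\gamma^\circ|)_i+(P|v-v^\circ|)_i\lesssim h$ by the Cauchy--Schwarz inequality. So, typically, $y_i$ and $\hat y_i$ equal $\alpha_i+o(1)$ for all $i$, and both are nonnegative. Then $\kappa/2<L-y_i\le L$ and $0\le\hat y_i<3$. This proves~\eqref{eq:crit} and~\eqref{eq:size}.

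\emph{Step 3: the increment of $L$.} Write $\Phi^A$ to display the graph, and let $\gamma'$ belong to $A'$. Since $v$ is a left null vector of the Jacobian, Taylor's formula gives
\[
\av v\,\delta L=\Av{v\big(\Phi^{A'}(\gamma')-\Phi^A(\gamma)\big)}=\Av{v\big(\Phi^{A'}(\gamma')-\Phi^A(\gamma')\big)}+O(\|\delta\gamma\|^2).
\]
The first term on the right is $O(h^2\av{\mathsf n})$. So is the second, since $h^4\|\mathsf n\|^2\lesssim h^2\av{\mathsf n}$. For one added edge we have $\|\delta\gamma\|^2\lesssim h^4/N$, and the first term equals $h^2N^{-1}(v_j\gamma_k+v_k\gamma_j+O(h^2))$.
\end{proof}

Let $\dot\zeta_{ij}=v_i+O(h^2)$ be the derivative of $\zeta_{ij}$ at $\gamma$ in the direction $v$. By~\eqref{eq:Phi} and~\eqref{eq:crit},
\begin{equation}\label{eq:cavity}
\frac1{\zeta_{ij}}=L-h^2\sum_{k\sim i,\,k\ne j}\zeta_{ki},\qquad\dot\zeta_{ij}=\zeta_{ij}^2h^2\sum_{k\sim i,\,k\ne j}\dot\zeta_{ki} .
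\end{equation}
The same formulas hold with $(\gamma_i,v_i)$ in place of $(\zeta_{ij},\dot\zeta_{ij})$ if the restriction $k\ne j$ is dropped.

\begin{lemma}\label{lem:cover}
With probability $1-o(1)$ we have $L=h\varrho$.
\end{lemma}

\begin{proof}
Assume Proposition~\ref{prop:known}(iii). Let $A_0$ be the adjacency matrix of a finite rooted subtree of the cover. Apply Gaussian elimination to $L-hA_0$, starting from the leaves. By induction and~\eqref{eq:cavity}, the pivot at a vertex over $i$ with parent over $j$ is at least $1/\zeta_{ij}$. The pivot at a root over $i$ is at least $1/\gamma_i$. So $L-hA_0$ is positive definite, and $h\varrho\le L$.

Conversely, let $z>h\varrho$. The Green functions at the roots of the branches of the cover give a positive solution $\zeta'$ of the first equation in~\eqref{eq:cavity}, with $z$ in place of $L$. Write the second equation as $\dot\zeta=\mathsf B\dot\zeta$, where $\mathsf B$ is a nonnegative matrix indexed by directed edges. By~\eqref{eq:size}, $\dot\zeta$ is strictly positive. Hence $\mathsf B$ has spectral radius one, and it has a nonzero left fixed vector $\pi\ge0$. Convexity of $1/x$ gives $(z-L)\zeta^2\ge(\mathsf B-1)(\zeta'-\zeta)$ entrywise. Pairing with $\pi$ yields $z\ge L$.
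\end{proof}

\subsection{Adding an edge}
Let $\cG$ be the set of graphs in $\Omega_1$ with the typical properties of Proposition~\ref{prop:known}, Lemma~\ref{lem:count} and Proposition~\ref{prop:tree}. Let $\Omega$ be the set of graphs in $\Omega_0\cap\cG$ that remain in $\cG$ when any one edge is added. Adding an edge multiplies the probability of a graph by $p/(1-p)$, so $\P(\Omega_0\setminus\Omega)\le N^{-90}$.

A pair $(j,k)$ is \emph{free} if $j\ne k$, $A_{jk}=0$, and both degrees are smaller than $d_*$. A superscript $+$ refers to the graph with this edge added. We recall that $u=v/\gamma$ and put $r_{jk}=(1-h^2\gamma_j\gamma_k)^{-1}$.

\begin{lemma}\label{lem:update}
On $\Omega$,
\[
\frac1{N^2}\sum_{(j,k)\ \mathrm{free}}\Big(|\gamma_j^+-\gamma_jr_{jk}|^2+|u_j^+-(u_j+h^2\gamma_j\gamma_ku_k)r_{jk}|^2\Big)\lesssim h^2N^{-1+\tau}.
\]
\end{lemma}

\begin{proof}
We have $\gamma_j^+=\zeta^+_{jk}/(1-h^2\zeta^+_{jk}\zeta^+_{kj})$. Moreover, $u_j^+$ is the logarithmic derivative of this expression in the direction $\dot\zeta^+$. It therefore suffices to prove the stated mean square bound for
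\[
X_{jk}=|\zeta_{jk}^+-\gamma_j|+|\dot\zeta^+_{jk}-v_j| .
\]
For an old edge let $D_{ab}=|\delta\zeta_{ab}|+|\delta\dot\zeta_{ab}|$, and let $x_a=|\delta\gamma_a|+|\delta v_a|$. Then $D_{ab}\lesssim x_a+x_b$. By~\eqref{eq:stab}, $\|x\|\lesssim h^2N^{-1/2}$ and $|\delta L|\lesssim h^2/N$. Subtracting the equations~\eqref{eq:cavity} of the two graphs gives, with sums over old edges,
\[
X_{jk}\lesssim|\delta L|+h^2\sum_{a\sim j}D_{aj},\qquad
D_{ab}\lesssim|\delta L|+h^2\one_{a\in\{j,k\}}+h^2\sum_{a'\sim a,\,a'\ne b}D_{a'a}.
\]
Let $\ell\in[0,\ell_*]$ be the largest integer such that $A$ has no non-backtracking walk from $j$ to $\{j,k\}$ with length in $[1,\ell]$. We can insert the second inequality $\ell$ times into the first without meeting the indicator. Bounding non-backtracking walks by all walks, we obtain
\[
X_{jk}\lesssim C^\ell\big(|\delta L|+(P^\ell x)_j+(P^{\ell+1}x)_j\big)\lesssim C^\ell h^2\big(h^\ell+N^{-1/2}\big).
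\]
The last step uses $P^\ell=(P-\Pi)^\ell+\sum_{a<\ell}P^{\ell-1-a}\Pi(P-\Pi)^a$.

By Lemma~\ref{lem:count} and the degree bound, a value $\ell<\ell_*$ occurs for a fraction $O(N^{\tau/2-1}(2d)^{\ell+1})$ of the pairs. These contribute $O(C^\ell h^2N^{\tau/2-1})$ to the mean square. The pairs with $\ell=\ell_*$ contribute $O(C^{\ell_*}h^4/N)$. Summing over $\ell$ proves the lemma.
\end{proof}

\section{Bounds on the Stieltjes transform and the extreme eigenvalues}\label{sec:local}

\subsection{The key estimate}
On $\cG$ we define $s(w)$ and $Q$ by~\eqref{eq:Q}. Note that $\im s>0$ for $\im w>0$.

Fix $n$. Let $\sigma,\Lambda$ and $w_1,\dots,w_n$ be deterministic with
\[
\beta\lesssim\sigma\le\Lambda\ll1,\qquad|w_l|\le\Lambda^2,\qquad\im w_l\asymp\beta^2 ,
\]
and put $\Psi=\sqrt{\beta\sigma}$, so that $\beta\lesssim\Psi\lesssim\sigma$. Write $s_l=s(w_l)$, $\mathbf s=(s_1,\dots,s_n)$ and $G_l=G(L+w_l)$. The index $l=1$ is omitted.

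Let $f\in C^2(\C^n)$ satisfy $|\nabla^af|\lesssim\sigma^{-a}$ for $a=0,1,2$, and suppose that $|s_l|\lesssim\Lambda$ and $|\im s_l|\lesssim\sigma$ on its support. For an arbitrary constant $c_1>0$ set
\[
F=f(\mathbf s)\one_\Omega,\qquad B=\Omega\cap\{\dist(\mathbf s,\supp f)\le c_1\sigma\},\qquad\|F\|_*=\E|F|+N^\tau\beta\,\P(B)+N^{-10}.
\]
With $\partial_l,\bar\partial_l$ the Wirtinger derivatives, let
\[
\partial_{ij}F=-\frac2N\one_\Omega\sum_l\Big(\partial_lf(\mathbf s)\,(G_l^2)_{ij}+\bar\partial_lf(\mathbf s)\,\overline{(G_l^2)_{ij}}\Big).
\]

\begin{proposition}\label{prop:key}
In this setting,
\begin{gather}
\E\big[|F|\,|Q-w+s^2|\big]\le o(1)\Lambda^2\|F\|_*,\qquad\E\big[|F|\,|\im(Q-w+s^2)|\big]\le o(1)\Lambda\sigma\|F\|_*,\label{eq:keyA}\\
\E[FQ]=\E\Av{FG_{ij}^2+G_{ij}\partial_{ij}F}_{ij}+o(1)\big(\Lambda\Psi\|F\|_*+\Psi^2\P(B)\big).\label{eq:keyB}
\end{gather}
The first term on the right side of~\eqref{eq:keyB} is $O(\Psi^2\P(B))$.
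\end{proposition}

Here $G_{ij}^2$ is the square of the entry. The estimates are uniform, given $c_1$, the implicit constants in the hypotheses and the rate at which $\Lambda\to0$. The proof is given in Section~\ref{sec:key}.

\subsection{Consequences}

\begin{lemma}\label{lem:disc}
Let $\im w\asymp\beta^2$, $s_0\in\C$ and $\Lambda=|s_0|+|w|^{1/2}\ll1$. Suppose that one of the following holds:
\begin{enumerate}
\item[(a)] $|s_0^2-w|\ge\Lambda^2/100$, and $\sigma=\Lambda$;
\item[(b)] $|s_0^2-w|<\Lambda^2/100$, $w=\beta^2(E+\ii)$ with $E\ge100$, and $\sigma=\im s_0\ge\beta/2$.
\end{enumerate}
Then for every fixed $k$,
\[
\P\big(\Omega\cap\{|s(w)-s_0|\le\sigma/2000\}\big)\lesssim(\beta/\Lambda)^k+N^{-10}.
\]
\end{lemma}

\begin{proof}
Consider the disc $|s-s_0|\le\sigma/1000$. In case (a), $|s^2-s_0^2|\le|s_0^2-w|/2$ on this disc. In case (b) we have $|\re s|\ge0.45\Lambda$ and $\im s\ge0.99\sigma$ there, while $\im w\le\Lambda\sigma/5$. In both cases there is a constant $\omega$ of modulus one with $\re(\omega(w-s^2))\gtrsim\Lambda\sigma$ on the disc. In case (b) we can take $\omega=\pm\ii$.

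Let $f\ge0$ be supported in the disc. Use the first bound of~\eqref{eq:keyA} in case (a) and the second in case (b). Together with~\eqref{eq:keyB} this gives
\[
\Lambda\sigma\,\E F\lesssim o(1)\Lambda\sigma\|F\|_*+\beta\sigma\,\P(B).
\]
Since $N^\tau\beta\le(\beta/\Lambda)^{1/2}$, we get $\E F\lesssim(\beta/\Lambda)^{1/2}\P(B)+N^{-10}$.

Take concentric discs $D_0\subset\dots\subset D_{2k}$ with equally spaced radii from $\sigma/2000$ to $\sigma/1000$. For each $a<2k$ choose $f$ and $c_1$ so that $f=1$ on $D_a$ and $B\subset\{s\in D_{a+1}\}$. Combining the resulting $2k$ inequalities proves the lemma.
\end{proof}

For $\theta=0$ we call the largest eigenvalue of $H$ trivial. All other eigenvalues, and all eigenvalues for $\theta=1$, are called nontrivial.

\begin{corollary}\label{cor:tight}
For fixed $W\in\C^+$, $k\ge1$ and $R\ge100(1+|W|)$,
\begin{gather}
\limsup_N\P\big(\Omega\cap\{|s(\beta^2W)|>R\beta\}\big)\le C_{k,W}R^{-k},\label{eq:tail}\\
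\limsup_N\P\big(\Omega\cap\{H\text{ has a nontrivial eigenvalue above }L+R\beta^2\}\big)\le C/R.\label{eq:norm}
\end{gather}
\end{corollary}

\begin{proof}
If $|w|\ll1$ and $\im w\asymp\beta^2$, then $s(w)=o(1)$ on $\Omega$ by Proposition~\ref{prop:known}(ii). For~\eqref{eq:tail}, every $s_0$ with $|s_0|>R\beta$ is of type (a). Cover each dyadic annulus by $O(1)$ discs from Lemma~\ref{lem:disc} and sum.

For~\eqref{eq:norm}, by Proposition~\ref{prop:known}(iii) and interlacing we need only consider eigenvalues below $L+o(1)$. Such an eigenvalue lies within $\beta^2$ of $L+E\beta^2$ for an integer $E$ with $R\le E\ll\beta^{-2}$. Then $\im s(w)\ge\beta/2$ at $w=\beta^2(E+\ii)$. The possible values of $s(w)$ of type (a) are covered by $O(1)$ discs for each dyadic value of $\Lambda\ge\beta\sqrt E$. Those of type (b) are covered by $O(E)$ discs. Lemma~\ref{lem:disc} with $k=6$ bounds the probability by $O(E^{-2}+N^{-8})$, and we sum over $E$.
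\end{proof}

\section{The self-consistent equation: Proof of Proposition~\ref{prop:key}}\label{sec:key}

Write $z=L+w$, $\eta=\im w$ and $t=g-\gamma$, so that $s=-\av t$ and $(N\eta)^{-1}\asymp\beta$. A term is \emph{negligible} if its expectation is bounded by the error in~\eqref{eq:keyB}.

\subsection{Elementary estimates}
Let $\psi_i^2=\av{|G_{ij}|^2}_j=|\im g_i|/(N\eta)$. For a graph in $\cG$ with $|\im m|\lesssim\sigma$ we have
\begin{equation}\label{eq:ward}
\|\psi\|\lesssim\Psi,\qquad N^{-1}\lesssim\psi_i^2\lesssim N^\tau\Psi^2,\qquad|(G^2)_{ij}|\le N\psi_i\psi_j .
\end{equation}
Indeed, by Proposition~\ref{prop:known}(ii), unit eigenvectors with eigenvalue in $[1,3]$ have squared entries $O(N^{\tau-1})$. The other eigenvalues contribute $O(\eta)$ to $\im g_i$. Note also that $\psi_i$ changes by a bounded factor if $z$ moves by at most $\eta/2$. By~\eqref{eq:ward}, $\av{|\partial_{ij}F|^2}_{ij}\lesssim\beta^2\one_B$, which proves the last sentence of Proposition~\ref{prop:key}.

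For $\theta=0$ the trivial eigenvalue gives an extra gain:
\begin{equation}\label{eq:perron}
|\av{G_{ij}}_j|\lesssim h(\psi_i+N^{-1}),\qquad|\av{(G^2)_{ij}}_j|\lesssim hN\psi_i\Psi,\qquad|\av{G_{ij}}_{ij}|\lesssim h^2\Psi .
\end{equation}
To see this, write $H\one=\sqrt d+\varphi$ with $\|\varphi\|\lesssim1$. Then $(z-\sqrt d)\av x=\av{(z-H)x}+\av{\varphi x}$ for every vector $x$. Take for $x$ the $i$-th column of $G$, the $i$-th column of $G^2$, and $G\one/N$.

Next add an edge $jk$, keeping the spectral parameter fixed. Put $x=G_{jk}$ and $D=(1-hx)^2-h^2g_jg_k=1+O(h)$. The determinant of $z-H$ is multiplied by $D$, and the new Green function $\widetilde G$ satisfies
\begin{equation}\label{eq:rank2}
\widetilde G_{ik}=\frac{(1-hx)G_{ik}+hg_kG_{ij}}D,\qquad\widetilde m=m+\frac{\partial_zD}{ND}.
\end{equation}
The superscript $+$ will also include the change of $z=L+w$. By~\eqref{eq:stab} this change is $O(h^2/N)$, so it moves $G_{ab}$ by $O(h^2\psi_a\psi_b)$.

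\begin{lemma}\label{lem:incr}
Let $A,A'\in\cG$ differ only in edges at one vertex, and suppose that $\im s\lesssim\sigma$ for $A$. Then $|\delta s|\lesssim N^\tau\beta\sigma$. If $A'$ arises by adding the edge $jk$, then
\[
\delta s=-\frac{2h}N(G^2)_{jk}+O(h^2)\big(\psi_j^2+\psi_k^2+\Psi^2\big).
\]
\end{lemma}

\begin{proof}
Let $i$ be the vertex, and let $G^{(i)}$ be the Green function of $H$ with row and column $i$ removed. By interlacing, $m(z)$ changes by $O(\beta)$, so~\eqref{eq:ward} holds for both graphs. For each of them, $\Tr G-\Tr G^{(i)}=(G^2)_{ii}/g_i=O(N^{1+\tau}\Psi^2)$. By~\eqref{eq:stab}, $|\av{\delta\gamma}|\lesssim N^{\tau-1}$ and $|\delta L|\lesssim1/N$. Since $|\partial_zm|\lesssim N\Psi^2$, the first claim follows. For one edge, the bounds on $\av{\delta\gamma}$ and $\delta L$ gain a factor $h^2$, and the second claim follows from~\eqref{eq:rank2}.
\end{proof}

\subsection{The error in the tree equations}
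Put $e=g(z-\Phi(g))$, so that $Q=\av{ue}$. By~\eqref{eq:Phi} and $zG=1+HG$,
\begin{equation}\label{eq:e}
e_i=\sum_jA_{ij}\xi_{ij}-\theta\sqrt d\,\av{G_{ij}}_j,\qquad\xi_{ij}=hG_{ij}-\Gamma(h^2g_ig_j).
\end{equation}

\begin{lemma}\label{lem:E}
There is a random variable $\cE\ge0$, not depending on $f$, such that $\E[|F|\cE^2]\lesssim\Psi^2\|F\|_*$ and, on $\Omega$,
\[
\|e\|\lesssim\cE,\qquad\frac hN\sum_{ij}A_{ij}|G_{ij}|\lesssim1+\sqrt d\,\cE .
\]
\end{lemma}

\begin{proof}
Fix $i$. For $j\ne i$ let $Z_j=\sum_{k\ne i,j}H_{ik}G^{(i)}_{kj}$. We use the Schur identities
\[
G_{ij}=g_i\big(H_{ij}G^{(i)}_{jj}+Z_j\big),\qquad g_j=G^{(i)}_{jj}+G_{ij}^2/g_i .
\]
They give $G^{(i)}_{jj}=O(1)$ and, for $j\sim i$,
\[
\xi_{ij}\big(1+hG_{ij}+\Gamma(h^2g_ig_j)\big)=hG_{ij}(1+hG_{ij})-h^2g_ig_j=hg_iZ_j+O(h^2p).
\]
Hence $e_i=g_i\sum_{j\ne i}H_{ij}Z_j+O(h^2\sum_{j\sim i}|Z_j|+p)$. The two bounds on $\Omega$ thus hold with
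\[
\cE^2=\av{\cE_i^2}_i,\qquad\cE_i^2=\Big|\sum_{j\ne i}H_{ij}Z_j\Big|^2+h^2\sum_{j\sim i}|Z_j|^2+p^2 .
\]

Now condition on the graph with vertex $i$ removed. Let $\bar F$ be the maximum of $|F|$ over all choices of row $i$. Suppose that $\bar F>0$, and let $z_0$ be the value of $z$ at a maximizer. Every choice in $\Omega$ has $|z-z_0|\lesssim1/N$. As a function of the spectral parameter, $\cE_i^2$ is nonnegative and subharmonic. It is therefore bounded by a constant times its mean over the circle of radius $\eta/2$ around $z_0$. This circle does not depend on row $i$.

On the circle, $\av{|G^{(i)}_{jk}|^2}_{jk}\lesssim\Psi^2$ by interlacing. For $\theta=0$ the proof of~\eqref{eq:perron} applies to $G^{(i)}$. The entries $H_{ij}$, $j\ne i$, are independent, with mean $(1-\theta)\sqrt d/N$ and variance at most $1/N$. So, with $G^\circ$ the off-diagonal part of $G^{(i)}$, the conditional expectation of $\cE_i^2$ at a point of the circle is at most a constant times
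\[
\av{|G^\circ_{jk}|^2}_{jk}+(1-\theta)\Big(d\,\Av{|\av{G^\circ_{jk}}_k|^2}_j+d^2|\av{G^\circ_{jk}}_{jk}|^2\Big)+p^2\lesssim\Psi^2 .
\]
Here restoring the diagonal costs $O(d^2\Psi^2/N)$. We conclude that $\E[|F|\cE_i^2]\lesssim\Psi^2\E\bar F$.

Finally, if $\bar F>0$, then $\Omega_0$ has conditional probability $1-o(1)$. Indeed, $i$ only has to have degree at most $d_*$ and to avoid a set of at most $N^\tau/d$ vertices. By Lemma~\ref{lem:incr}, $\bar F\le|F|+CN^\tau\beta\one_B$ on $\Omega$. Hence $\E\bar F\le2\E[\bar F\one_{\Omega_0}]\lesssim\|F\|_*$.
\end{proof}

\begin{proof}[Proof of~\eqref{eq:keyA}]
We work on $B$. Write $\Phi(x)=1/x+Px+h^2\mathcal R(x)$, where $\mathcal R_i(x)=\sum_jP_{ij}R(x_i,x_j)$. On bounded sets $R$ is analytic with bounded derivatives, and it is real for real arguments. The identity $\Phi(g)-\Phi(\gamma)=w-e/g$ and its imaginary part give
\[
\|t\|\lesssim\|Pt\|+h^2\|t\|+|w|+\|e\|,\qquad\|\im t\|\lesssim\|P\im t\|+h^2\|\im t\|+\eta+\|e\|.
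\]
Since $\|Px\|\le|\av x|+Ch\|x\|$, we obtain
\begin{equation}\label{eq:t}
\|t\|\lesssim\Lambda+\cE,\qquad\|\im t\|\lesssim\sigma+\cE .
\end{equation}
By~\eqref{eq:crit}, the function $x\mapsto\av{ux(L-\Phi(x))}=\av{u(Lx-1-xPx-h^2x\mathcal R(x))}$ vanishes at $\gamma$ together with its gradient. Therefore
\[
Q=w\av{ug}-\av{ut\,Pt}+h^2X,\qquad|X|\lesssim\|t\|^2,\quad|\im X|\lesssim\|t\|\,\|\im t\| .
\]
We have $\av{ug}=\av{u\gamma}+\av{ut}$, and $\av{u\gamma}=1+O(h)$ is real. The real bilinear form $\av{ux\,Py}-\av x\av y$ has norm $O(h)$. As $\eta\lesssim\Lambda\sigma$, this yields
\[
|Q-w+s^2|\lesssim(h+\Lambda)(\Lambda+\cE)^2,\qquad|\im(Q-w+s^2)|\lesssim(h+\Lambda)(\Lambda+\cE)(\sigma+\cE).
\]
Use $\Lambda+\cE\le(\Lambda/\sigma)(\sigma+\cE)$, Lemma~\ref{lem:E} and $\Psi\lesssim\sigma$ to conclude.
\end{proof}

\subsection{Integration by parts}
For functions $X_{jk}$ on $\cG$ bounded by $N^{10}$,
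\begin{equation}\label{eq:ibp}
\E\Big[\one_\Omega\sum_{jk}A_{jk}X_{jk}\Big]=\frac p{1-p}\,\E\Big[\one_\Omega\sum_{(j,k)\ \mathrm{free}}X_{jk}^+\Big]+O(N^{-50}).
\end{equation}
Indeed, if we extend $X_{jk}$ by zero, the identity is exact with $\Omega_0$ in place of $\Omega$.

Let $B'$ be defined as $B$, with $c_1/4$ in place of $c_1$. Write $\psi_{l,j}$ and $\cE_l$ for the quantities belonging to $w_l$, and set
\[
\Theta_j=\sigma^{-1}\one_{B'}\Big(\Psi^2+\sum_l\psi_{l,j}^2\Big)\lesssim N^\tau\beta .
\]
Lemma~\ref{lem:incr} and Taylor's formula show that $F^+=f(\mathbf s^+)\one_\Omega$ satisfies
\begin{equation}\label{eq:F}
F^+=F+h\,\partial_{jk}F+O(h^2)(\Theta_j+\Theta_k),\qquad|\partial_{jk}F|\lesssim\Theta_j+\Theta_k .
\end{equation}
Apply Lemma~\ref{lem:E} to a cutoff that equals one on the $c_1\sigma/4$-neighborhood of $\supp f$ and vanishes outside the $c_1\sigma/2$-neighborhood. Since $\|\psi^2\|\lesssim\beta\|\im t\|$, it gives with~\eqref{eq:t}
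\begin{equation}\label{eq:Theta}
\E[\one_{B'}\cE_l^2]\lesssim\Psi^2\big(\P(B)+N^{-10}\big),\qquad\E\|\Theta\|\lesssim\beta\big(\P(B)+N^{-10}\big).
\end{equation}
Recall that $p\ll\beta^2$ and $d\Psi^2\lesssim1$. By~\eqref{eq:t},~\eqref{eq:Theta} and Lemma~\ref{lem:E}, each of the following is negligible:
\begin{equation}\label{eq:negl}
h|F|\Psi\|t\|,\qquad\sqrt h\,\sigma\|\Theta\|,\qquad\sqrt h\,\Psi^2\one_B,\qquad N^{-2/5}\Psi\one_B,\qquad p(1+\sqrt d\,\cE)\one_{B'} .
\end{equation}

\begin{lemma}\label{lem:first}
Up to negligible terms,
\[
\E[FQ]=\E\Av{FG_{ij}^2+G_{ij}\partial_{ij}F}_{ij}+\sqrt d\;\E\big[F\av{G_{ij}u_i(r_{ij}-\theta)}_{ij}\big].
\]
\end{lemma}

\begin{proof}
Let $(j,k)$ be free, and use the notation of~\eqref{eq:rank2}. Put $Y=h\widetilde G_{jk}$ and $\xi=Y-\Gamma(h^2\widetilde g_j\widetilde g_k)$. A direct computation gives
\[
Y(1+Y)-h^2\widetilde g_j\widetilde g_k=hx/D,\qquad D(1+2Y)=1+h^2(g_jg_k-x^2).
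\]
The left side of the first identity equals $\xi(1+2Y-\xi)$. Hence
\[
\xi\big(1+h^2(g_jg_k-x^2)-D\xi\big)=hx .
\]
As $\xi=O(h)$, this implies $\xi=hx/(1+h^2g_jg_k)+h^2x^2+O(h^3|x|^2)$. Including the change of $z$, we find
\[
d\,\xi^+_{jk}=\frac{\sqrt d\,x}{1+h^2\gamma_j\gamma_k}+x^2+O(h)\Big(|x|\big(|x|+|t_j|+|t_k|\big)+\psi_j^2+\psi_k^2\Big).
\]
Multiply this by $F^+u_j^+$. Use~\eqref{eq:F} and $u_j^+=u_j+O(h^2)$, and use Lemma~\ref{lem:update} in the term with $\sqrt d\,F$. The result is
\begin{equation}\label{eq:main}
d\,F^+u_j^+\xi_{jk}^+\approx\sqrt d\,Fx\,\frac{(u_j+h^2\gamma_j\gamma_ku_k)r_{jk}}{1+h^2\gamma_j\gamma_k}+u_j\big(Fx^2+x\,\partial_{jk}F\big).
\end{equation}
Here and below, $\approx$ means that the absolute value of the difference, set to zero for pairs that are not free, has an average bounded by a constant times the sum of the terms in~\eqref{eq:negl}. This follows from the Cauchy--Schwarz inequality and~\eqref{eq:ward}.

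The right side of~\eqref{eq:main} is $O(\sqrt d\,|x|\one_{B'})$ for all pairs. By Lemmas~\ref{lem:count} and~\ref{lem:E}, the pairs that are not free contribute to its average at most
\[
C\one_{B'}\big(\sqrt d/N+p(1+\sqrt d\,\cE)+N^{(\tau-1)/2}\Psi\big).
\]
Dropping the factor $(1-p)^{-1}$ in~\eqref{eq:ibp} costs $O(p\sqrt d\,\Psi\one_B)$. Both errors are negligible. So by~\eqref{eq:e} and~\eqref{eq:ibp}, $\E[FQ]$ is the expected average of the right side of~\eqref{eq:main}, minus $\theta\sqrt d\,\E[F\av{u_jG_{jk}}_{jk}]$.

Exchanging $j$ and $k$ in the term with $u_k$ turns the average of the first term in~\eqref{eq:main} into $\sqrt d\,F\av{G_{jk}u_jr_{jk}}_{jk}$. In the second term we may replace $u_j$ by one. Indeed, $\av{(u-1)^2\psi^2}\lesssim h\sigma\|\Theta\|$ on $B'$, so the error is $O(\sqrt h)(\sigma\|\Theta\|+\Psi^2\one_B)$.
\end{proof}

\subsection{The linear term}
The next lemma completes the proof of Proposition~\ref{prop:key}.

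\begin{lemma}
The term $\sqrt d\,F\av{G_{ij}u_i(r_{ij}-\theta)}_{ij}$ is negligible.
\end{lemma}

\begin{proof}
\emph{Step 1: test functions.} Fix $\chi\in C_c^\infty(\R)$ with $\chi(a)=a$ on an interval containing all possible values of the $\gamma_i$. Put $r(a,a')=(1-h^2\chi(a)\chi(a'))^{-1}$, so that $r_{jk}=r(\gamma_j,\gamma_k)$. For $V:\R\to\C$ define $\nu(V)=\av{V(\gamma_k)}_k$ and
\[
(TV)(a)=\Big\langle\gamma_kr\,V(ar)+\sqrt d\,\big(rV(\gamma_kr)-V(\gamma_k)\big)\Big\rangle_k,\qquad r=r(a,\gamma_k).
\]
Let $\|V\|_{C^b}$ be the sum of the suprema of $V$ and its first $b$ derivatives. We have $\av\gamma=1+O(h)$, and $r-1$ is compactly supported and $O(h^2)$ with all derivatives. Hence $T$ has norm at most $1+O(h)$ on $C^1$ and on $C^2$, and $T1=1+O(h)$. As $z=2+o(1)$, the inverse $M=(z-T)^{-1}$ is bounded on both spaces, and $M1=1+o(1)$.

Let $U_i(a)=u_i\gamma_i\chi(a)r(\gamma_i,a)$ and
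\[
V_i=hMU_i+(1-\theta)\frac{u_i+h\nu(MU_i)}{h-\nu(M1)}\,M1 .
\]
Then $\|V_i\|_{C^2}\lesssim h^\theta$, and
\begin{equation}\label{eq:V}
zV_i-TV_i-(1-\theta)\sqrt d\,\nu(V_i)=hU_i+(1-\theta)\sqrt d\,u_i=\sqrt d\,u_i\big(r(\gamma_i,\cdot)-\theta\big).
\end{equation}
Differentiating the definition of $T$ with respect to $\gamma_k$ shows that $\|(T^+-T)V\|_{C^1}\lesssim\|\delta\gamma\|\,\|V\|_{C^2}$. The resolvent identity for $M$ and~\eqref{eq:stab} now give, for every free pair,
\begin{equation}\label{eq:dV}
\Av{\|V_i^+-V_i\|_{C^1}^2}_i\lesssim h^4/N .
\end{equation}

\emph{Step 2: adding an edge.} Multiply the identity
\[
zG_{ij}-\delta_{ij}=h\sum_kG_{ik}A_{kj}-\theta\sqrt d\,\av{G_{ik}}_k
\]
by $FV_i(\gamma_j)$, average over $i$ and $j$, and apply~\eqref{eq:ibp} to $A_{kj}$. The term $\delta_{ij}$ is negligible. By~\eqref{eq:rank2}, with $r=r_{jk}$,
\begin{multline*}
G^+_{ik}=r(G_{ik}+h\gamma_kG_{ij})+h(G_{jk}G_{ik}+t_kG_{ij})\\
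+O(h^2)\Big(\big(|G_{ik}|+|G_{ij}|\big)\big(|G_{jk}|+|t_j|+|t_k|\big)+\psi_i^2+\psi_j^2+\psi_k^2\Big).
\end{multline*}
By~\eqref{eq:dV} and Lemma~\ref{lem:update}, $V_i^+(\gamma_j^+)-V_i(\gamma_jr)$ has mean square $O(h^2N^{\tau-1})$. With~\eqref{eq:F} we obtain
\begin{gather*}
\sqrt d\,F^+G_{ik}^+V_i^+(\gamma_j^+)\approx Fr\big(\sqrt d\,G_{ik}+\gamma_kG_{ij}\big)V_i(\gamma_jr)+V_i(\gamma_j)X_{ijk},\\
X_{ijk}=FG_{jk}G_{ik}+Ft_kG_{ij}+G_{ik}\partial_{jk}F .
\end{gather*}
The right side of the first line is $O(\sqrt d)(|G_{ik}|+|G_{ij}|)\one_B$. Including the pairs $(j,k)$ that are not free, and dropping $(1-p)^{-1}$, therefore costs $O(p\sqrt d+N^{(\tau-1)/2})\Psi\one_B$. This is negligible.

The average over $i,j,k$ of the first term is exactly $F\av{G_{ij}((TV_i)(\gamma_j)+\sqrt d\,\nu(V_i))}_{ij}$, as one sees by exchanging $j$ and $k$ in the part with $G_{ik}$. By~\eqref{eq:V} we conclude that, up to negligible terms,
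\[
\sqrt d\;\E\big[F\av{G_{ij}u_i(r_{ij}-\theta)}_{ij}\big]=\E\av{V_i(\gamma_j)X_{ijk}}_{ijk}.
\]

\emph{Step 3: the remainder.} It remains to show that
\[
|\av{V_i(\gamma_j)X_{ijk}}_{ijk}|\lesssim h|F|\Psi\|t\|+h\Psi^2\one_B .
\]
For $\theta=1$ this follows from~\eqref{eq:ward}, because $V_i=O(h)$. For $\theta=0$ write $V_i(\gamma_j)=V_i(1)+O(|\gamma_j-1|)$. Apply~\eqref{eq:perron} to the first part, and the Cauchy--Schwarz inequality with $\|\gamma-1\|\lesssim h$ to the second. For all $i,k,l$ this gives
\[
|\av{V_i(\gamma_j)G_{jk}}_j|\lesssim h\psi_k,\qquad|\av{V_i(\gamma_j)(G_l^2)_{jk}}_j|\lesssim hN\psi_{l,k}\Psi ,
\]
and likewise with $\overline{G_l}$ in place of $G_l$. Each term of $X_{ijk}$ has exactly one factor depending on $j$. Averaging over $j$ first proves the claim.
\end{proof}

\section{Tracy--Widom and Gaussian limits: Proof of Theorems~\ref{thm:tw} and~\ref{thm:gauss}}\label{sec:tw}

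\subsection{The upper edge}
On $\Omega$, write the eigenvalues of $H$ as $L+\beta^2x_a$ and put
\[
S_N(W)=\beta^{-1}s(\beta^2W)=\beta^{-1}\av\gamma+\sum_a\frac1{x_a-W}.
\]
Off $\Omega$ set $S_N=0$. Nevanlinna functions whose value at one point is bounded form a normal family. So by~\eqref{eq:tail}, the sequence $S_N$ is tight for locally uniform convergence on $\C^+$. Let $S$ be a subsequential limit in distribution. Locally uniform convergence implies vague convergence of the representing measures, so $S$ is particle-generated. By~\eqref{eq:tail}, its values have finite moments of all orders.

Fix $W_1,\dots,W_n\in\C^+$ and $\phi\in C_c^2(\C^n)$. Apply Proposition~\ref{prop:key} with $w_l=\beta^2W_l$, $\sigma=\beta$, $\Lambda=C\beta$ and $f(\mathbf s)=\phi(\mathbf s/\beta)$. With $\mathcal K_N$ formed from $S_N$, the spectral theorem gives
\[
\av{G_{ij}^2}_{ij}=\beta^2S_N'(W_1),\qquad-\frac{1}{N\beta}\av{G_{ij}(G_l^2)_{ij}}_{ij}=\beta^2\mathcal K_N(W_1,W_l).
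\]
Divide~\eqref{eq:keyA} and~\eqref{eq:keyB} by $\beta^2$ and let $N\to\infty$. We obtain
\begin{equation}\label{eq:stein}
\E\Big[\big(S(W_1)^2-W_1+S'(W_1)\big)\phi+2\sum_l\big(\mathcal K(W_1,W_l)\,\partial_l\phi+\mathcal K(W_1,\overline W_l)\,\bar\partial_l\phi\big)\Big]=0,
\end{equation}
where $\phi$ is evaluated at $(S(W_l))_l$. The passage to the limit is justified because the integrand is a bounded continuous function of $S$.

All values and derivatives of $S$ that occur here are $O(|S(\ii)|)$. By dominated convergence,~\eqref{eq:stein} extends to polynomials $\phi$ in the variables and their conjugates. This gives~\eqref{eq:loop}. By Theorem~\ref{thm:BH}, $\sum_a\delta_{x_a}$ converges in distribution, for the vague topology, to the $\mathrm{Airy}_1$ process. For $\theta=0$ the trivial eigenvalue escapes to $+\infty$. By~\eqref{eq:norm}, no nontrivial eigenvalue does. Hence the $k$ largest nontrivial $x_a$ converge in distribution to $(\chi_a)_{a\le k}$.

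\subsection{The lower edge and independence}
Sections~\ref{sec:local} and~\ref{sec:key} apply to $-H$ as well. One replaces $h$ by $-h$, and $\sqrt d=1/h$ by $-\sqrt d$, in all identities. The quantities $L,\gamma,v$ depend only on $h^2$ and do not change. So the smallest eigenvalues of $H$ have the same limit. We mark the quantities belonging to $-H$ with a superscript~$-$.

In the proof of Proposition~\ref{prop:key}, the variables $s_2,\dots,s_n$ enter only through~\eqref{eq:ward}, \eqref{eq:perron}, \eqref{eq:t} and Lemmas~\ref{lem:incr} and~\ref{lem:E}, each applied to a single index $l$. We may therefore form some of them with $-H$. The corresponding terms of $\partial_{ij}F$ then contain $-(G_l^-)^2$ in place of $G_l^2$, where $G_l^-=(z_l+H)^{-1}$ and $z_l=L+w_l$. Since $GG_l^-=(G+G_l^-)/(z+z_l)$, we have $|\Tr G(G_l^-)^2|\lesssim N^2\Psi^2$, and the same holds with $\overline{G_l^-}$. These terms contribute $O(\beta/N)\ll\beta^2$ to~\eqref{eq:keyB}.

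Let $(S,S^-)$ be a joint subsequential limit. Let $Y\ge0$ be a compactly supported $C^2$ function of finitely many values of $S^-$, with $\E Y=1$. We have just shown that~\eqref{eq:stein} holds with the extra factor $Y$. By Theorem~\ref{thm:BH}, the poles of $S$ form the $\mathrm{Airy}_1$ process under the measure $Y\,\mathrm d\P$. As $Y$ is arbitrary, they are independent of $S^-$. Together with Lemma~\ref{lem:cover}, this proves Theorem~\ref{thm:tw}.\qed

\subsection{Proof of Theorem~\ref{thm:gauss}}
By~\eqref{eq:stab}, $L$ is $O(h^2/N)$-Lipschitz on $\cG$ for the Hamming distance. Extend it to all graphs with the same Lipschitz constant, and put $X=L-h^2\bar d$. Adding an edge always changes $X$ by $O(h^2/N)$. On $\Omega$, by~\eqref{eq:dL}, adding $jk$ changes it by
\[
\frac{h^2}N\big(v_j\gamma_k+v_k\gamma_j-2+O(h)\big).
\]
By~\eqref{eq:size}, this has mean square $O(h^6/N^2)$ over the pairs. Since $\P(\Omega)\to1$, the Efron--Stein inequality gives
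\[
\operatorname{Var}X\le p\sum_{j<k}\E\big[(1-A_{jk})(X^+-X)^2\big]=o(ph^4)=o(h^2/N).
\]
Set $\varrho_N=\E L/h$. By Lemma~\ref{lem:cover}, $\sqrt N(\varrho-\varrho_N-h(\bar d-\E\bar d))\to0$ in probability. The number of edges is binomial, so $h(\bar d-\E\bar d)$ is asymptotically Gaussian with variance $2/N$. Since $L=2+O(h)$ on $\Omega$, it also follows that $\varrho_N=(2+o(1))\sqrt d$. This proves the theorem for $\varrho$. By Theorem~\ref{thm:tw}, the eigenvalues in question differ from $\varrho$ by a quantity of order $\sqrt d\,N^{-2/3}\ll N^{-1/2}$.\qed

\begin{thebibliography}{99}
\bibitem{ADK1} Alt, J., Ducatez, R., Knowles, A.: \emph{Extremal eigenvalues of critical Erd\H{o}s--R\'enyi graphs}, Ann. Probab. \textbf{49} (2021).
\bibitem{ADK2} Alt, J., Ducatez, R., Knowles, A.: \emph{Delocalization transition for critical Erd\H{o}s--R\'enyi graphs}, Commun. Math. Phys. \textbf{388} (2021).
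\bibitem{ADK3} Alt, J., Ducatez, R., Knowles, A.: \emph{The completely delocalized region of the Erd\H{o}s--R\'enyi graph}, Electron. Commun. Probab. \textbf{27} (2022), arXiv:2109.03227.
\bibitem{ADK4} Alt, J., Ducatez, R., Knowles, A.: \emph{Poisson statistics and localization at the spectral edge of sparse Erd\H{o}s--R\'enyi graphs}, Ann. Probab. \textbf{51} (2023).
\bibitem{Ao} Aomoto, K.: \emph{Point spectrum on a quasi homogeneous tree}, Pacific J. Math. \textbf{147} (1991).
\bibitem{BBK} Benaych-Georges, F., Bordenave, C., Knowles, A.: \emph{Spectral radii of sparse random matrices}, Ann. Inst. H. Poincar\'e Probab. Statist. \textbf{56} (2020).
\bibitem{BH} Bourgade, P., Huang, J.: \emph{Loop equations characterize random matrix statistics}, arXiv:2607.07617 (2026).
\bibitem{Bulk} \emph{Bulk universality for Erd\H{o}s--R\'enyi graphs with diverging mean degree}, arXiv:2612.28928 (2026).
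\bibitem{Ch} Chen, L. H. Y.: \emph{Poisson approximation for dependent trials}, Ann. Probab. \textbf{3} (1975).
\bibitem{EKYY1} Erd\H{o}s, L., Knowles, A., Yau, H.-T., Yin, J.: \emph{Spectral statistics of Erd\H{o}s--R\'enyi graphs I: Local semicircle law}, Ann. Probab. \textbf{41} (2013).
\bibitem{EKYY2} Erd\H{o}s, L., Knowles, A., Yau, H.-T., Yin, J.: \emph{Spectral statistics of Erd\H{o}s--R\'enyi graphs II: Eigenvalue spacing and the extreme eigenvalues}, Commun. Math. Phys. \textbf{314} (2012).
\bibitem{FO} Feige, U., Ofek, E.: \emph{Spectral techniques applied to sparse random graphs}, Random Structures Algorithms \textbf{27} (2005).
\bibitem{GK} Garza-Vargas, J., Kulkarni, A.: \emph{Spectra of infinite graphs via freeness with amalgamation}, Canad. J. Math. \textbf{75} (2023).
\bibitem{HK} He, Y., Knowles, A.: \emph{Fluctuations of extreme eigenvalues of sparse Erd\H{o}s--R\'enyi graphs}, Probab. Theory Rel. Fields \textbf{180} (2021), arXiv:2005.02254.
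\bibitem{HKM} He, Y., Knowles, A., Marcozzi, M.: \emph{Local law and complete eigenvector delocalization for supercritical Erd\H{o}s--R\'enyi graphs}, Ann. Probab. \textbf{47} (2019), arXiv:1808.09437.
\bibitem{HeKn} Henheik, J., Knowles, A.: \emph{Bernoulli flow for Erd\H{o}s--R\'enyi graphs}, arXiv:2609.15566 (2026).
\bibitem{HLW} Hoory, S., Linial, N., Wigderson, A.: \emph{Expander graphs and their applications}, Bull. Amer. Math. Soc. \textbf{43} (2006).
\bibitem{HLY} Huang, J., Landon, B., Yau, H.-T.: \emph{Transition from Tracy--Widom to Gaussian fluctuations of extremal eigenvalues of sparse Erd\H{o}s--R\'enyi graphs}, Ann. Probab. \textbf{48} (2020).
\bibitem{HMY} Huang, J., McKenzie, T., Yau, H.-T.: \emph{Ramanujan property and edge universality of random regular graphs}, arXiv:2412.20263 (2024).
\bibitem{HY} Huang, J., Yau, H.-T.: \emph{Edge universality of sparse random matrices}, arXiv:2206.06580 (2022).
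\bibitem{Lee} Lee, J.: \emph{Higher order fluctuations of extremal eigenvalues of sparse random matrices}, Ann. Inst. H. Poincar\'e Probab. Statist. \textbf{60} (2024).
\bibitem{LS} Lee, J. O., Schnelli, K.: \emph{Local law and Tracy--Widom limit for sparse random matrices}, Probab. Theory Rel. Fields \textbf{171} (2018), arXiv:1605.08767.
\bibitem{LR} Lei, J., Rinaldo, A.: \emph{Consistency of spectral clustering in stochastic block models}, Ann. Statist. \textbf{43} (2015).
\bibitem{TY} Tikhomirov, K., Youssef, P.: \emph{Outliers in spectrum of sparse Wigner matrices}, Random Structures Algorithms \textbf{58} (2021).
\end{thebibliography}
\end{document}
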